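# All invariant hyperkähler metrics on complex adjoint orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact semisimple Lie group. We classify the $G$-invariant hyperkähler metrics compatible with the Kirillov–Kostant–Souriau form on every complex adjoint orbit, and on every cover of one. We assume nothing about cohomogeneity, completeness, asymptotics or potentials. On a nilpotent orbit the metrics are parametrised by an explicit real vector space modulo a finite group. Those with a Kähler potential correspond to a linear subspace, whose codimension is the second Betti number of the orbit. The classifications of Kobak–Swann and Villumsen in cohomogeneity at most three are special cases.

## 1. Introduction

Let $G$ be a compact, connected, simply connected Lie group with Lie algebra $\mathfrak g$, and let $G_c$ and $\mathfrak g_c$ be the complexifications. Write $\langle\,,\rangle$ for minus the Killing form, and put $|A|^2=\langle A,\bar A\rangle$.

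Fix $X\in\mathfrak g_c$ and a subgroup $H$ of finite index in its stabiliser, with Lie algebra $\mathfrak h$. Put $M=G_c/H$ and $x=eH$. The map $\nu(ax)=\mathrm{Ad}_aX$ is a covering of the orbit $\mathcal O$ of $X$. Let $\xi_A$ be the vector field on $M$ generated by $A\in\mathfrak g_c$. The complex structure and the Kirillov–Kostant–Souriau form are
$$I\xi_A=\xi_{iA},\qquad \Sigma(\xi_A,\xi_B)=\langle\nu,[A,B]\rangle .$$

Let $\mathcal H(M)$ be the set of $G$-invariant hyperkähler structures $(g,I,J,K)$ on $M$ whose Kähler forms $\omega_1=g(I\cdot,\cdot)$, $\omega_2$, $\omega_3$ satisfy $\omega_2+i\omega_3=\Sigma$. Such a structure is determined by $g$.

### Previous results

Kronheimer [Kr1, Kr2], Biquard [Bq] and Kovalev [Kv] constructed elements of $\mathcal H(\mathcal O)$ for every orbit, using Nahm's equations. Twistor methods give further invariant structures that are locally modelled on orbits [SC, B1], so the classification is a global problem. To my knowledge, every classification so far needs an extra hypothesis.

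* **A hyperkähler potential.** On a nilpotent orbit, only Kronheimer's metric has an invariant hyperkähler potential (Brylinski [Br]).
* **Low cohomogeneity.** Dancer and Swann [DS] treated cohomogeneity one. Metrics with an invariant Kähler potential on nilpotent orbits were classified by Kobak and Swann [KS1, KS2] in cohomogeneity one and two, and by Villumsen [V] in cohomogeneity three. Villumsen proved that such a metric is unique unless $\mathfrak g$ is $\mathfrak{sp}(3)$, $\mathfrak{su}(6)$, $\mathfrak{so}(7)$, $\mathfrak{so}(12)$ or $\mathfrak e_7$. In those cases there is a one-parameter family.
* **Hermitian symmetric spaces.** Biquard–Gauduchon [BG] and Mykytyuk [My] treated their cotangent bundles and invariant domains in them.
* **Completeness.** Bielawski [B1], [B2, §2.2] showed that complete, locally $G_c$-homogeneous hyperkähler manifolds are the Nahm moduli spaces attached to semisimple orbits. This does not apply to the incomplete metrics on nilpotent orbits.
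* **Algebraicity and asymptotics.** Kotani [Ko1, Ko2] proved uniqueness and Torelli-type theorems for algebraic hyperkähler metrics asymptotic to a given cone.

### New results

For $\tau\in\mathfrak g$, the operator $\mathrm{ad}(i\tau)$ is self-adjoint. Let $\mathfrak l_\tau$ be its kernel and $\mathfrak n_\tau$ the sum of its positive eigenspaces. Then $\mathfrak p_\tau=\mathfrak l_\tau\oplus\mathfrak n_\tau$ is the Lie algebra of a parabolic subgroup $P_\tau=L_\tau N_\tau$. Put
$$\mathcal T=\{\tau\in\mathfrak g:\ H\subset P_\tau,\ \ \mathfrak n_\tau\subset[\mathfrak p_\tau,X]\}.$$

Let $g\in\mathcal H(M)$, and let $\mu_1:M\to\mathfrak g$ be the moment map of $\omega_1$. Call $\tau\in\mathfrak g$ a *weight* of $g$ at $x$ if
$$|\tau|=\inf_M|\mu_1|\qquad\text{and}\qquad\langle\mu_1(px),\tau\rangle\ge|\tau|^2\quad\text{for all }p\in P_\tau. \tag{1}$$

**Theorem A.** *Every $g\in\mathcal H(M)$ has exactly one weight, and the weight is a bijection $\mathcal H(M)\to\mathcal T$. For the metric $g_\tau$ of weight $\tau$, the following are equivalent:*

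1. *$\omega_1$ has a $G$-invariant Kähler potential;*
2. *$\omega_1$ is exact;*
3. *$\langle\tau,\mathfrak h\rangle=0$, that is, $\tau\in[\mathfrak g_c,X]$.*

Now let $\mathcal O$ be nilpotent. It is birationally induced from a birationally rigid nilpotent orbit $\mathcal O_0$ in a Levi subalgebra $\mathfrak l_0$, and this pair is unique up to conjugacy (see §2). Choose $\mathfrak l_0=\bar{\mathfrak l}_0$, and put
$$\mathfrak a=\mathfrak z(\mathfrak l_0)\cap\mathfrak g,\qquad W=N_{G_c}(\mathfrak l_0,\mathcal O_0)/L_0 .$$
The group $W$ is finite.

**Theorem B.** *For every nilpotent orbit there is a natural bijection $\mathcal H(\mathcal O)\cong\mathfrak a/W$, under which $0$ is Kronheimer's metric. The metrics with an invariant Kähler potential correspond to $\mathfrak a_0/W$, where $\mathfrak a_0\subset\mathfrak a$ is a linear subspace of codimension $b_2(\mathcal O)$. In particular, Kronheimer's metric is the only element of $\mathcal H(\mathcal O)$ if and only if $\mathcal O$ is birationally rigid.*

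Write $d=\dim\mathfrak a$ and $d_0=\dim\mathfrak a_0$.

**Corollary C.** *Let $\mathcal O$ have Jordan type $\lambda_1\ge\lambda_2\ge\cdots$, padded with zeros.*

* *For $\mathfrak{su}(n)$ we have $d=\lambda_1-1$ and $d_0=\lambda_1-\#\{\text{distinct nonzero parts}\}$.*
* *For $\mathfrak{sp}(n)$ and $\mathfrak{so}(n)$, put $s=\sum_i\lfloor(\lambda_i-\lambda_{i+1})/2\rfloor$. Then $d=d_0=s$, with the following exception. Suppose $\mathfrak g$ is orthogonal and the only odd parts are two consecutive terms $\lambda_j,\lambda_{j+1}$. Then $d=s+1$, while $d_0=s$ if $\lambda_j=\lambda_{j+1}$ and $d_0=s+1$ otherwise.*

For the orbits of cohomogeneity three listed in [V], the result is as follows.

| $\mathfrak g$ | orbit | $d$ (all metrics) | $d_0$ (with potential) |
|---|---|---|---|
| $\mathfrak{su}(n)$ | $(2^3,1^{n-6})$ | $1$ | $1$ if $n=6$, else $0$ |
| $\mathfrak{sp}(n)$ | $(2^3,1^{2n-6})$ | $1$ if $n=3$, else $0$ | $1$ if $n=3$, else $0$ |
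| $\mathfrak{so}(n)$ | $(2^6,1^{n-12})$ | $1$ if $n=12,14$, else $0$ | $1$ if $n=12$, else $0$ |
| $\mathfrak{so}(7)$ | $(3,2^2)$ | $1$ | $1$ |
| $\mathfrak e_7$ | $(3A_1)''$ | $1$ | $1$ |

The last column is Villumsen's classification.

**Corollary D.**

1. *On a semisimple orbit, every element of $\mathcal H(\mathcal O)$ is a Kronheimer–Biquard–Kovalev metric. Completeness need not be assumed.*
2. *On a nilpotent orbit, let $D_c$ be multiplication by $c\in\mathbb C^*$. Every $g\in\mathcal H(\mathcal O)$ is $D_c$-invariant for $|c|=1$. As $c\to\infty$, the metrics $|c|^{-1}D_c^*g$ converge in $C^\infty_{\rm loc}$ to Kronheimer's metric.*
3. *For any parabolic subgroup $P$, a $G$-invariant hyperkähler metric on $T^*(G_c/P)$ compatible with the canonical complex symplectic structure is determined by its restriction to the zero section.*

The metrics $g_\tau$ are obtained as limits of Kronheimer–Biquard–Kovalev metrics. The new content is that there are no others, the exact parameter set, and the criterion for a potential. We do not give closed formulas for the potentials, as [KS2, V] do in low cohomogeneity.

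The proof uses three known ideas. Bielawski [B1] used the gradient flow of $|\mu_1|^2$ in the complete case. Donaldson [D] used convexity in $G\backslash G_c$ to prove uniqueness for Nahm's equations. Directions of steepest descent at infinity come from geometric invariant theory [Ke, KLM].

The main new steps are the following. The flow exists for all positive time even when $g$ is incomplete (Lemma 2). This forces a universal bound on $g$ (Lemma 3). That bound gives both the constraint $\mathfrak n_\tau\subset[\mathfrak p_\tau,X]$ and the compactness needed for existence.

## 2. Conventions and quoted results

Since $G$ is semisimple, each $\omega_k$ has a unique equivariant moment map $\mu_k:M\to\mathfrak g$. For $A,B\in\mathfrak g$,
$$d\langle\mu_k,A\rangle=\iota_{\xi_A}\omega_k,\qquad \omega_k(\xi_A,\xi_B)=\langle\mu_k,[A,B]\rangle. \tag{2}$$
We have $\mu_2+i\mu_3=\nu$. The fields $\xi_A$ with $A\in\mathfrak g$ span $TM$ over $\mathbb C$. Hence an invariant closed $(1,1)$-form is determined by its moment map.

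Let $e_1,\dots,e_n$ be an orthonormal basis of $\mathfrak g$. For $Z\in\mathfrak g_c$ we have $\sum_a|[e_a,Z]|^2=|Z|^2$, so $\|\mathrm{ad}Z\|\le|Z|$.

Let $\kappa(Z)$ be the sum of the squared moduli of the eigenvalues of $\mathrm{ad}Z$. It is continuous in $Z$, and
$$\kappa(Z)=\inf_{a\in G_c}|\mathrm{Ad}_aZ|^2 .$$
Indeed, $\kappa(Z)\le|Z|^2$ by Schur's inequality, with equality when $[Z,\bar Z]=0$, and every orbit closure contains such an element.

We use these standard facts about parabolic subgroups:

* $G_c=GP_\tau$, and $G\cap P_\tau$ centralises $\tau$.
* $\mathfrak n_\tau^\perp=\mathfrak p_\tau$, and $\mathrm{Ad}_p\tau\in\tau+\mathfrak n_\tau$ for $p\in P_\tau$.
* $a\in P_\tau$ if and only if $e^{-it\tau}ae^{it\tau}$ stays bounded as $t\to+\infty$.

Theorem A relies on two further results.

**(KBK) Existence** ([Kr1, Kr2, Bq, Kv]; see also [B2, §2.2]). *Let $\tau_1,\tau_2,\tau_3\in\mathfrak g$ commute, and suppose $\tau_1$ is central in the centraliser of $\zeta=\tau_2+i\tau_3$. Let $e$ be a nilpotent element commuting with $\zeta$. Then the orbit of $\zeta+e$ carries a metric in $\mathcal H$ for which $(\tau_1,\tau_2,\tau_3)$ lies in the closure of the image of $(\mu_1,\mu_2,\mu_3)$.*

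In these papers the orbit is a moduli space of solutions $T(t)$ of Nahm's equations on $[0,\infty)$ with $T_k(t)\to\tau_k$. After normalising signs and scale, the moment map is $(T_k(0))_{k=1,2,3}$. The last assertion of (KBK) holds because translation in $t$ preserves the moduli space.

**(R) Interior regularity** (Calabi, Evans–Krylov; see [HT, §2]). *Ricci-flat Kähler metrics on a ball in $\mathbb C^N$ that are uniformly equivalent to the Euclidean metric are uniformly bounded in every $C^k$ on smaller balls.*

Theorem B also uses induction of orbits. Let $P=LN$ be a parabolic subgroup and $\mathcal O'\subset\mathfrak l$ a nilpotent orbit.

**(I1)** ([LS], [CM, §7.1]). A unique orbit $\mathcal O=\mathrm{Ind}\,\mathcal O'$ meets $\mathcal O'+\mathfrak n$ in a dense open set. The intersection $\mathcal O\cap(\overline{\mathcal O'}+\mathfrak n)$ is a single $P$-orbit.

The induction is called *birational* if the map $G_c\times_P(\overline{\mathcal O'}+\mathfrak n)\to\overline{\mathcal O}$ has degree one. Equivalently, the $G_c$-stabilisers of points of that $P$-orbit lie in $P$. An orbit is *birationally rigid* if it is not birationally induced from a proper Levi subalgebra.

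**(I2)** ([Lo, §4], [LMM, §2]). The induced orbit and the property of being birational depend only on $(\mathfrak l,\mathcal O')$. Induction is transitive, and a two-step induction is birational exactly when both steps are.

**(I3)** ([Lo, §4]; see also [LMM]). Every nilpotent orbit of a reductive Lie algebra is birationally induced from a pair $(\mathfrak l_0,\mathcal O_0)$ with $\mathcal O_0$ birationally rigid. This pair is unique up to conjugacy, and $b_2(\mathcal O_0)=0$.

## 3. A Hamilton–Jacobi equation

Fix $g\in\mathcal H(M)$ and put $m=\inf_M|\mu_1|$. The following identity is the quadratic part of the constancy of the spectral curve, familiar from the twistor approach. We prove it directly.

**Lemma 1.** *On $M$,*
$$|\mu_1|^2=m^2+\tfrac12\big(|\nu|^2-\kappa(X)\big). \tag{3}$$

*Proof.* Work at one point, and let $T_k$ be the value of $\mu_k$ there. Put
$$I_\theta=\cos\theta\,I+\sin\theta\,J,\qquad T_\theta=\cos\theta\,T_2-\sin\theta\,T_1 .$$
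The form $\Sigma_\theta=\cos\theta\,\omega_2-\sin\theta\,\omega_1+i\omega_3$ is nondegenerate and complex bilinear for $I_\theta$. Let $w_\theta=\xi_{T_\theta}+I_\theta\xi_{T_3}$. By (2), for all $B\in\mathfrak g$,
$$\Sigma_\theta(w_\theta,\xi_B)=\langle T_\theta+iT_3,[T_\theta+iT_3,B]\rangle=0 .$$
For small $\theta$, the vectors $\xi_B$ and $I_\theta\xi_B$ span the tangent space. Hence $w_\theta=0$.

Evaluating and differentiating at $\theta=0$ gives $\xi_{T_2}=-I\xi_{T_3}$ and $\xi_{T_1}=J\xi_{T_3}$. Therefore
$$I\xi_{T_1}=J\xi_{T_2}=K\xi_{T_3}.$$
These vectors are the gradients of the three functions $\frac12|\mu_k|^2$. So $|\mu_1|^2-\frac12|\nu|^2$ is constant, and taking infima identifies the constant. ∎

Let $S=G\backslash G_c$, with base point $o=G$. Identify $T_{Ga}S$ with $\mathfrak g$ by sending $A$ to the velocity of $t\mapsto Ge^{itA}a$, and give this vector length $|A|$.

Then $S$ is a symmetric space of noncompact type, these curves are its geodesics, and $G_c$ acts isometrically on the right. The sectional curvature on an orthonormal pair $A,B$ is $-|[A,B]|^2$, so $\mathrm{Ric}(A,A)=-|A|^2$. The distance function is convex on $S\times S$.

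There is a unique function $F:S\to\mathbb R$, the Kempf–Ness function, with
$$F(o)=0,\qquad \nabla F(Ga)=\mu_1(ax).$$
To see this, consider the 1-form on $G_c$ whose value at $a$ on the right-invariant field $A\in\mathfrak g_c$ is $\mathrm{Im}\langle\mu_1(ax),A\rangle$. It descends to $S$. For $A,B\in\mathfrak g$, its exterior derivative on $(iA,iB)$ is $g(\xi_B,\xi_A)-g(\xi_A,\xi_B)=0$. Since $S$ is contractible, the form is exact.

Put $V(Ga)=\frac14|\mathrm{Ad}_aX|^2$. Differentiating twice along geodesics gives
$$\nabla^2F(A,A)=|\xi_A(ax)|_g^2,\qquad \nabla^2V(A,A)=|[A,\nu(ax)]|^2 .$$
So $F$ and $V$ are convex, and $\Delta V=|\nu|^2$. Lemma 1 becomes
$$\tfrac12|\nabla F|^2=V+\text{const}. \tag{4}$$
A *gradient line* will mean a solution of $\dot\gamma=-\nabla F(\gamma)$.

**Lemma 2.** *Every gradient line exists for all $t\ge0$ and satisfies $\nabla_t\dot\gamma=\nabla V$. Its speed decreases to $m$. The distance between two gradient lines is nonincreasing.*

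*Proof.* Convexity of $F$ gives both monotonicity statements. The speed is therefore bounded, and $S$ is complete, so $\gamma$ exists for all $t\ge0$. By (4), $\nabla_t\dot\gamma=\nabla_{\nabla F}\nabla F=\nabla V$.

Let $m'\ge m$ be the limiting speed. Then $F(\gamma(t))/t\to-m'^2$. For any $q\in S$ we have $\mathrm{dist}(q,\gamma(t))\le m't+o(t)$, and convexity gives
$$F(\gamma(t))\ge F(q)-|\nabla F(q)|\,\mathrm{dist}(q,\gamma(t)).$$
Hence $m'^2\le m'|\nabla F(q)|$ for all $q$. So $m'=m$. ∎

**Lemma 3.** *At every point of $M$,*
$$\sum_a|\xi_{e_a}|_g^2\le\sqrt{n\,(|\mu_1|^2+|\nu|^2)},\qquad n=\dim\mathfrak g .$$

*Proof.* The left side is $\Delta F$. Along a gradient line put $u=\Delta F\ge0$ and $R=|\mu_1|^2+|\nu|^2$. By Lemmas 1 and 2, $R$ is nonincreasing. Bochner's formula applied to (4) reads
$$\Delta V=|\nabla^2F|^2+\langle\nabla F,\nabla\Delta F\rangle+\mathrm{Ric}(\nabla F,\nabla F).$$
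Thus
$$\dot u=|\nabla^2F|^2-R\ge u^2/n-R(0).$$
If $u(0)^2>nR(0)$, then $u$ blows up in finite time. This contradicts Lemma 2. ∎

## 4. The weight

Write $\gamma_\tau(t)=Ge^{-it\tau}$. For $a\in G_c$, the rays $\gamma_\tau a$ and $\gamma_\tau$ stay at bounded distance exactly when $a\in P_\tau$.

**Proposition 4.** *The metric $g$ has exactly one weight $\tau$. It satisfies*
$$|\mu_1(px)-\tau|^2\le|\mu_1(px)|^2-m^2\qquad(p\in P_\tau), \tag{5}$$
*and every gradient line satisfies $\mathrm{dist}(\gamma(t),\gamma_\tau(t))=o(t)$.*

*Proof. Existence.* Let $\gamma$ be the gradient line starting at $o$, and write $\gamma(t)=\gamma_{\tau_t}(t)$ with $\tau_t\in\mathfrak g$. Then $\limsup|\tau_t|\le m$. So a subsequence converges to some $\tau$ with $|\tau|\le m$.

For $0\le s\le t$, convexity gives $F(\gamma_{\tau_t}(s))\le\frac stF(\gamma(t))$. In the limit,
$$F(\gamma_\tau(s))\le-m^2s .$$

Fix $p\in P_\tau$, and let $\sigma_s:[0,s]\to S$ be the geodesic from $Gp$ to $\gamma_\tau(s)$. Convexity of the distance gives $\mathrm{dist}(\sigma_s(1),\gamma_\tau(1)p)=O(1/s)$. So $\dot\sigma_s(0)$ tends to the initial velocity $-\tau$ of $\gamma_\tau p$. Convexity of $F$ gives
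$$dF(\dot\sigma_s(0))\le\frac{F(\gamma_\tau(s))-F(Gp)}{s}.$$
Letting $s\to\infty$, we get $\langle\mu_1(px),\tau\rangle\ge m^2$.

Since $G_c=GP_\tau$, we have $\inf_p|\mu_1(px)|=m$. Hence $m|\tau|\ge m^2$. Together with $|\tau|\le m$ this gives $|\tau|=m$, so $\tau$ is a weight.

*Asymptotics.* Let $\tau$ be any weight. Expanding the square and using (1) gives (5).

The formula $\psi_t(Gp)=\gamma_\tau(t)p$, for $p\in P_\tau$, defines a smooth flow on $S$. The function $\mathrm{dist}(\psi_tq,\psi_tq')$ is convex and bounded for $t\ge0$, hence nonincreasing. So $\psi_t$ is 1-Lipschitz for $t\ge0$.

Let $\gamma$ be any gradient line. By (5), the curve $s\mapsto\psi_{t-s}(\gamma(s))$, $0\le s\le t$, has speed at most $(|\dot\gamma(s)|^2-m^2)^{1/2}$. This tends to zero as $s\to\infty$, by Lemma 2. Hence $\mathrm{dist}(\gamma(t),\psi_t(\gamma(0)))=o(t)$. Finally, $\psi_t(\gamma(0))$ stays at bounded distance from $\gamma_\tau(t)$.

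*Uniqueness.* Two weights satisfy $t|\tau-\tau'|\le\mathrm{dist}(\gamma_\tau(t),\gamma_{\tau'}(t))=o(t)$. ∎

Definition (1) shows how the weight depends on the base point:
$$\text{the weight at }kpx\text{ is }\mathrm{Ad}_k\tau\qquad(k\in G,\ p\in P_\tau). \tag{6}$$

**Proposition 5.** *Two metrics in $\mathcal H(M)$ with the same weight are equal.*

*Proof.* Let $F,F'$ be their Kempf–Ness functions, and let $\gamma,\gamma'$ be the respective gradient lines from a point $q$. Both solve $\nabla_t\dot\gamma=\nabla V$, and $V$ does not depend on the metric.

Put $f(t)=\mathrm{dist}(\gamma(t),\gamma'(t))$. Where $f>0$, let $v,v'$ be the initial and final unit tangents of the geodesic from $\gamma(t)$ to $\gamma'(t)$. Convexity of the distance and of $V$ gives
$$\ddot f\ge dV(v')-dV(v)\ge0 .$$
So the continuous nonnegative function $f$ is convex. We have $f(0)=0$, and $f=o(t)$ by Proposition 4. Hence $f\equiv0$.

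It follows that $\nabla F(q)=\nabla F'(q)$ for all $q$. So the moment maps agree, and therefore the Kähler forms agree. ∎

**Proposition 6.** *The weight $\tau$ of $g$ lies in $\mathcal T$.*

*Proof.* An element $h\in H$ acts isometrically on $S$ and preserves $\nabla F$. So it maps gradient lines to gradient lines. By Proposition 4, $\mathrm{dist}(\gamma_\tau(t)h,\gamma_\tau(t))=o(t)$. This function is convex, so it is bounded. Thus $H\subset P_\tau$, and in particular $X\in\mathfrak h\subset\mathfrak p_\tau$.

It remains to prove $\mathfrak n_\tau\subset[\mathfrak p_\tau,X]$. We may assume $\tau\ne0$, and we drop the subscript $\tau$. Let $\delta$ be the least positive eigenvalue of $\mathrm{ad}(i\tau)$, and let $r=\dim_{\mathbb C}\mathfrak n$.

The claim is unchanged if $x$ is replaced by $px$ with $p\in P$. So we may assume $|\mu_1(x)|^2\le m^2+\delta^2/4$.

Put $x_t=e^{-it\tau}x$ for $t\ge0$. Since $X\in\mathfrak p$, we have $|\nu(x_t)|\le|X|$. By (3) and (5),
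$$|\mu_1(x_t)-\tau|\le\delta/2 .$$
By (2) and Lemma 3, the operator norm of $d\nu:(T_{x_t}M,g)\to\mathfrak g_c$ is bounded uniformly in $t$.

For $A=A_1+iA_2$ with $A_1,A_2\in\mathfrak g$, equation (2) gives
$$|\xi_A|_g^2-|\xi_{\bar A}|_g^2=-4\langle\mu_1,[A_1,A_2]\rangle=-2\langle[i\mu_1,A],\bar A\rangle. \tag{7}$$
On $\bar{\mathfrak n}$ we have $\mathrm{ad}(i\tau)\le-\delta$. Therefore
$$|\xi_A(x_t)|_g^2\ge\delta|A|^2\qquad(A\in\bar{\mathfrak n}).$$

Let $\Phi_t:T_xM\to T_{x_t}M$ be the differential of $e^{-it\tau}$. It is complex linear and sends $\xi_A$ to $\xi_{\mathrm{Ad}(e^{-it\tau})A}$. So it expands the $r$-dimensional space $\{\xi_A(x):A\in\bar{\mathfrak n}\}$ by a factor of at least $ce^{\delta t}$, with $c>0$ independent of $t$.

The map $\Phi_t$ preserves $\Sigma$, so $\Phi_t^*J\Phi_t=J$, where $*$ denotes the adjoint. Since $J$ is an isometry, $\Phi_t$ and $\Phi_t^{-1}$ have the same singular values. Hence there is a complex $r$-dimensional subspace $E_t\subset T_xM$ with
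$$|\Phi_tw|_g\le c^{-1}e^{-\delta t}|w|_g\qquad(w\in E_t).$$
Let $E$ be a limit point of the $E_t$ in the Grassmannian as $t\to\infty$. Since $\Phi_t$ preserves $\Sigma$, the space $E$ is $\Sigma$-isotropic.

For unit vectors $w\in E_t$, the bound on $d\nu$ gives
$$\mathrm{Ad}(e^{-it\tau})\,d\nu(w)=d\nu(\Phi_tw)\to0$$
uniformly. The operator $\mathrm{Ad}(e^{-it\tau})$ does not shrink the component in $\mathfrak l\oplus\bar{\mathfrak n}$. So $d\nu(E)\subset\mathfrak n$, and equality holds by dimension.

Thus $\mathfrak n$ is an isotropic subspace of $T_X\mathcal O=[\mathfrak g_c,X]$. Let $B=[A,X]\in\mathfrak n$. For every $B'=[A',X]\in\mathfrak n$,
$$\langle A,B'\rangle=\langle X,[A,A']\rangle=0 .$$
Hence $A\in\mathfrak n^\perp=\mathfrak p$, and $B\in[\mathfrak p,X]$. ∎

## 5. Existence

**Lemma 7.** *The metric in (KBK) has weight $\tau_1$ at $Z=\zeta+e$.*

*Proof.* Let $\tau$ be its weight at $Z$. By Proposition 6, both $\zeta$ and $e$ lie in $\mathfrak p_\tau$. We have $|\mathrm{Ad}(e^{-it\tau})\zeta|^2\ge\kappa(\zeta)=|\zeta|^2$, so the $\mathfrak n_\tau$-component of $\zeta$ vanishes. Thus $\tau$ commutes with $\zeta$, and hence with $\tau_1,\tau_2,\tau_3$.

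Let $f$ be an invariant polynomial on $\mathfrak g_c$. Its restriction to $\mathfrak p_\tau$ factors through $\mathfrak p_\tau/\mathfrak n_\tau$. In this quotient $e$ is nilpotent and commutes with $\zeta+s\tau$. So
$$f(\mathrm{Ad}_pZ+s\tau)=f(\zeta+s\tau)\qquad(p\in P_\tau,\ s\in\mathbb C).$$

Choose points $y_j=\mathrm{Ad}_{k_jp_j}Z$, with $k_j\in G$ and $p_j\in P_\tau$, such that $y_j\to\zeta$ and $\mu_1(y_j)\to\tau_1$. Then $|y_j|^2\to\kappa(Z)$. By (3) and (5), $\mu_1(y_j)-\mathrm{Ad}_{k_j}\tau\to0$. Consequently
$$f(\zeta+s\tau_1)=\lim_j f(y_j+s\,\mathrm{Ad}_{k_j}\tau)=f(\zeta+s\tau).$$

Take a Cartan subalgebra containing $\tau,\tau_1,\tau_2,\tau_3$. For each $s$, some Weyl group element sends $\zeta+s\tau_1$ to $\zeta+s\tau$. One element $w$ serves for two values of $s$, so $w\zeta=\zeta$ and $w\tau_1=\tau$. The stabiliser of $\zeta$ is generated by reflections in roots that vanish on $\zeta$, and these roots vanish on $\tau_1$. Hence $\tau=\tau_1$. ∎

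**Proposition 8.** *Every $\tau\in\mathcal T$ is the weight of a metric in $\mathcal H(M)$.*

*Proof. Step 1: nearby orbits.* Drop the subscript $\tau$. We have $X\in\mathfrak h\subset\mathfrak p$. Let $Y$ be the $\mathfrak l$-component of $X$, and $\mathfrak l_Y$ its centraliser in $\mathfrak l$. Since $[\mathfrak p,X]=[\mathfrak l,Y]\oplus\mathfrak n$, we get $\dim\mathfrak h=\dim\mathfrak l_Y$.

Put $X_\varepsilon=X+\varepsilon\tau$, with orbit $\mathcal O_\varepsilon$ and centraliser $\mathfrak h_\varepsilon$. For small $\varepsilon\ne0$, the operator $\mathrm{ad}(Y+\varepsilon\tau)$ is invertible on $\mathfrak n\oplus\bar{\mathfrak n}$. So the $N$-orbit of $Y+\varepsilon\tau$ is open in $Y+\varepsilon\tau+\mathfrak n$. It is also closed, because $N$ is unipotent. Thus $X_\varepsilon$ is $N$-conjugate to $Y+\varepsilon\tau$, and
$$\dim\mathfrak h_\varepsilon=\dim\mathfrak l_Y=\dim\mathfrak h .$$

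After conjugation by $L$, the semisimple part of $Y+\varepsilon\tau$ has the form $\tau_2+i\tau_3$ with commuting $\tau_2,\tau_3\in\mathfrak l\cap\mathfrak g$. Its centraliser lies in $\mathfrak l$, so (KBK) applies with $\tau_1=\tau$. By Lemma 7 and (6), we obtain $g^\varepsilon\in\mathcal H(\mathcal O_\varepsilon)$ of weight $\tau$ at $X_\varepsilon$.

Write $\pi_\varepsilon(a)=\mathrm{Ad}_aX_\varepsilon$. By (3) and (1), for $a\in G_c$ and $p\in P$,
$$|\mu_1^\varepsilon(\pi_\varepsilon a)|^2=|\tau|^2+\tfrac12\big(|\mathrm{Ad}_aX_\varepsilon|^2-\kappa(X_\varepsilon)\big),\qquad\langle\mu_1^\varepsilon(\pi_\varepsilon p),\tau\rangle\ge|\tau|^2. \tag{8}$$

*Step 2: the limit.* Let $H^0$ be the identity component of $H$, and let $\pi_0:G_c\to\tilde M=G_c/H^0$ be the projection. Choose a complement $\mathfrak v$ to $\mathfrak h$ in $\mathfrak g_c$. Since $\mathrm{ad}X_\varepsilon$ has constant rank, there are linear isomorphisms $j_\varepsilon:\mathfrak h\to\mathfrak h_\varepsilon$, smooth in $\varepsilon$, with $j_0=\mathrm{id}$.

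Fix $a\in G_c$. The maps
$$(z,w)\mapsto a\exp(z)\exp(j_\varepsilon w)$$
are holomorphic charts of $G_c$ on a fixed neighbourhood of $0\in\mathfrak v\times\mathfrak h$. They depend smoothly on $\varepsilon$, including at $\varepsilon=0$. In these charts $\pi_\varepsilon$ depends only on $z$, and $z$ is a local coordinate on its target.

The coordinate vector fields have the form $\xi_{A(z)}$, with $A(z)\in\mathfrak g_c$ independent of $\varepsilon$. By Lemma 3 and (8), the metrics $g^\varepsilon$ are uniformly bounded above in the coordinate $z$.

Their volume forms are a fixed multiple of $\Sigma^k\wedge\bar\Sigma^k$, where $2k=\dim_{\mathbb C}M$. In the coordinate $z$ these converge to a nowhere vanishing form. So the $g^\varepsilon$ are also uniformly bounded below. They are Ricci-flat, so (R) applies.

By a diagonal argument, the forms $\pi_\varepsilon^*\omega_1^\varepsilon$ converge in $C^\infty_{\rm loc}(G_c)$ along some sequence $\varepsilon\to0$. In each chart the limit is pulled back from a Kähler form in $z$. The fibres of $\pi_0$ are connected, so the limit descends to a $G$-invariant Kähler form on $\tilde M$. The hyperkähler conditions pass to smooth limits, so we obtain $\tilde g\in\mathcal H(\tilde M)$.

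The moment maps converge, by the second formula in (2). So (8) also holds at $\varepsilon=0$. This says that $\tilde g$ has weight $\tau$.

*Step 3: descent.* For $h\in H$, pull $\tilde g$ back by the deck transformation $aH^0\mapsto ahH^0$. Since $h\in P$, the pullback again satisfies (1) with the same $\tau$. By Proposition 5 it equals $\tilde g$. So $\tilde g$ descends to $M$. ∎

Propositions 4, 5, 6 and 8 prove the bijection in Theorem A.

## 6. Potentials

We now finish the proof of Theorem A. Let $g=g_\tau$. Since $H$ preserves $dF$, we have $F(qh)=F(q)+\chi(h)$ for a continuous homomorphism $\chi:H\to\mathbb R$. For $A\in\mathfrak h$ and every $a\in G_c$,
$$d\chi(A)=\mathrm{Im}\langle\mu_1(ax),\mathrm{Ad}_aA\rangle .$$

Write a gradient line as $\gamma(t)=Gp_t$ with $p_t\in P_\tau$. By Lemma 2, $\mathrm{dist}(\gamma(t),\gamma(t)e^{sA})$ is nonincreasing in $t$. Dividing by $s$ and letting $s\to0^+$ shows that $|\mathrm{Im}\,\mathrm{Ad}_{p_t}A|$ is nonincreasing. The same holds for $iA$, so $\mathrm{Ad}_{p_t}A$ is bounded.

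By (5), $\mu_1(p_tx)\to\tau$. Also $\langle\tau,\mathrm{Ad}_{p_t}A\rangle=\langle\tau,A\rangle$, because $A\in\mathfrak p_\tau$. Hence $d\chi(A)=\mathrm{Im}\langle\tau,A\rangle$. Applying this to $A$ and $iA$ gives
$$\langle\mu_1(ax),\mathrm{Ad}_aA\rangle=\langle\tau,A\rangle\qquad(a\in G_c,\ A\in\mathfrak h). \tag{9}$$
In particular, condition 3 does not depend on the base point.

**3 ⇒ 1.** Here $d\chi=0$. The group $H$ has finitely many components, so $\chi=0$. Thus $\rho(ax)=F(Ga)$ is a well-defined invariant function on $M$, and $d\rho(I\xi_A)=\langle\mu_1,A\rangle$ for $A\in\mathfrak g$. By Cartan's formula, the invariant closed $(1,1)$-form $2i\partial\bar\partial\rho=-d(d\rho\circ I)$ has moment map $\mu_1$. So it equals $\omega_1$.

**1 ⇒ 2.** This is immediate.

**2 ⇒ 3.** By averaging, $\omega_1=d\alpha$ with $\alpha$ invariant. Then $\langle\mu_1,A\rangle=-\alpha(\xi_A)$ for $A\in\mathfrak g$.

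Choose the base point so that $H\cap G$ is a maximal compact subgroup of $H$. By (9), $\tau$ is orthogonal to $\mathfrak h\cap\mathfrak g$. The algebra $\mathfrak h$ is the sum of $(\mathfrak h\cap\mathfrak g)\otimes\mathbb C$ and the Lie algebra of the unipotent radical of $H$. The latter consists of nilpotent elements of $\mathfrak p_\tau$, and these are orthogonal to $\tau$. So $\langle\tau,\mathfrak h\rangle=0$. ∎

## 7. Nilpotent orbits

### Proof of Theorem B

Take $M=\mathcal O$ nilpotent. Let $\mathcal D$ be the set of pairs $(\tau,\mathcal O')$, up to $G_c$-conjugacy, where $\tau\in\mathfrak g$ and $\mathcal O'\subset\mathfrak l_\tau$ is a nilpotent orbit from which $\mathcal O$ is birationally induced.

**Step 1: $\mathcal T\cong\mathcal D$.** For $\tau\in\mathcal T$, let $\mathcal O'$ be the $L_\tau$-orbit of the $\mathfrak l_\tau$-component of $X$. The condition $\mathfrak n_\tau\subset[\mathfrak p_\tau,X]$ says that $P_\tau\cdot X$ is open in $\mathcal O'+\mathfrak n_\tau$. So $\mathcal O=\mathrm{Ind}\,\mathcal O'$. The condition $H\subset P_\tau$ says that this induction is birational. This defines a map $\mathcal T\to\mathcal D$.

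Conversely, take $(\tau,\mathcal O')\in\mathcal D$. Since $G_c=GP_\tau$, we can conjugate the pair by $G$ so that $X\in\mathcal O'+\mathfrak n_\tau$. Then $\tau\in\mathcal T$ by (I1). So the map is surjective.

Suppose $a\in G_c$ conjugates the pair of $\tau\in\mathcal T$ to the pair of $\tau'\in\mathcal T$. Then $X$ and $\mathrm{Ad}_a^{-1}X$ both lie in $\mathcal O'+\mathfrak n_\tau$. By (I1), $a\in HP_\tau=P_\tau$. Hence $\tau'-\tau\in\mathfrak n_\tau\cap\mathfrak g=0$, and the map is injective.

By (6), the resulting bijection $\mathcal H(\mathcal O)\cong\mathcal D$ does not depend on the base point.

**Step 2: $\mathfrak a/W\cong\mathcal D$.** Send $\tau\in\mathfrak a$ to $(\tau,\mathrm{Ind}_{\mathfrak l_0}^{\mathfrak l_\tau}\mathcal O_0)$. This lies in $\mathcal D$ by (I2). The space $\mathfrak a$ consists of the elements of $\mathfrak z(\mathfrak l_0)$ with imaginary $\mathrm{ad}$-eigenvalues. So $W$ preserves $\mathfrak a$, and the map is constant on $W$-orbits.

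Given $(\tau,\mathcal O')\in\mathcal D$, apply (I3) to $\mathcal O'\subset\mathfrak l_\tau$. By (I2), the resulting birationally rigid pair also induces $\mathcal O$ birationally. So some $a\in G_c$ conjugates it to $(\mathfrak l_0,\mathcal O_0)$. Then $\mathrm{Ad}_a\tau\in\mathfrak a$ maps to the given class. This proves surjectivity.

Suppose $a$ conjugates the pair of $\tau\in\mathfrak a$ to the pair of $\tau'\in\mathfrak a$. By (I3) in $\mathfrak l_{\tau'}$, there is $l\in L_{\tau'}$ such that $la$ normalises $(\mathfrak l_0,\mathcal O_0)$. Since $\mathrm{Ad}_{la}\tau=\tau'$, this proves injectivity.

Kronheimer's metric has weight $0$, by Lemma 7.

**Step 3: the condition for a potential is linear.** Let $Q=L_0N_Q$ be a parabolic subgroup, and choose $X_Q$ in the $Q$-orbit $\mathcal O\cap(\mathcal O_0+\mathfrak n_Q)$. Its stabiliser $H_Q$ lies in $Q$, and $\mathfrak n_Q\subset[\mathfrak g_c,X_Q]$. Hence each $z\in\mathfrak a$ defines a $G_c$-invariant section $r_Q(z)$ of the normal bundle of $\mathcal O$ in $\mathfrak g_c$. Its value at every point of that $Q$-orbit is the class of $z$. The map $r_Q$ is linear.

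Given $\tau\in\mathfrak a$, choose $Q\subset P_\tau$. The metric labelled by $\tau$ has weight $\tau$ at $X_Q$. By Theorem A, it has a potential exactly when $r_Q(\tau)=0$. It therefore suffices to show that $r_Q=r_{Q'}$ for any two such parabolic subgroups.

By linearity we may test this on elements $z$ with centraliser $\mathfrak l_0$. Let $Y$ be the $\mathfrak l_0$-component of $X_Q$. As in Proposition 8, for $\varepsilon\in\mathbb C^*$ there is a unique $u(\varepsilon)\in N_Q$ with
$$X_Q+\varepsilon z=\mathrm{Ad}_{u(\varepsilon)}(Y+\varepsilon z),$$
and $u$ is algebraic in $\varepsilon$.

Since $G_c/Q'$ is projective, the curve $u(\varepsilon)Q'$ extends over $\varepsilon=0$. So there is a curve $b(\varepsilon)\in G_c$, holomorphic near $0$, with $b(\varepsilon)u(\varepsilon)\in Q'$ for $\varepsilon\ne0$. Then
$$c(\varepsilon)=\mathrm{Ad}_{b(\varepsilon)}(X_Q+\varepsilon z)-\varepsilon z$$
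lies in $\overline{\mathcal O_0}+\mathfrak n_{Q'}$, and $c(0)\in\mathcal O$. By (I1), $c(\varepsilon)$ lies in the open $Q'$-orbit for small $\varepsilon$. So $c'(0)$ is tangent to $\mathcal O$, which gives
$$\mathrm{Ad}_{b(0)}z-z\in[\mathfrak g_c,c(0)] .$$
Thus $r_Q(z)$ and $r_{Q'}(z)$ agree at $c(0)$, and hence everywhere. Put $\mathfrak a_0=\ker r_Q$. It is $W$-invariant, since having a potential is a property of the metric.

**Step 4: the codimension.** Write $\mathbb X(\cdot)$ for the group of algebraic characters. For an algebraic subgroup $C$ of the simply connected group $G_c$, we have $\mathrm{Pic}(G_c/C)=\mathbb X(C)$ [KKV], and $b_2(G_c/C)=\operatorname{rank}\mathbb X(C)$.

Identify $\mathfrak a$ with $\mathbb X(L_0)\otimes\mathbb R$ by $\tau\mapsto i\langle\tau,\cdot\rangle$. Then $\mathfrak a_0$ is the kernel of the restriction map to $\mathbb X(H_Q)\otimes\mathbb R$. We must show that this map is onto.

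Let $C$ be the stabiliser of $Y$ in $L_0$. Since $b_2(\mathcal O_0)=0$, the map $\mathbb X(L_0)\to\mathbb X(C)$ has finite cokernel.

The smooth variety $U=G_c\times_Q(\mathcal O_0+\mathfrak n_Q)$ is an affine bundle over $G_c/CN_Q$. It contains $\mathcal O$ as an open subset. So the restriction map
$$\mathbb X(C)=\mathrm{Pic}(U)\longrightarrow\mathrm{Pic}(\mathcal O)=\mathbb X(H_Q)$$
is onto. Hence $\operatorname{codim}\mathfrak a_0=\operatorname{rank}\mathbb X(H_Q)=b_2(\mathcal O)$. ∎

### Proof of Corollary C and the table

Let $m_i$ be the multiplicity of $i$ in $\lambda$. The reductive parts of the stabilisers are listed in [CM, §6.1].

In type A, the orbit is birationally induced from the zero orbit of the Levi subalgebra whose blocks are the $\lambda_1$ columns of $\lambda$. So $d=\lambda_1-1$. The reductive stabiliser in $PGL_n$ is $(\prod GL_{m_i})/\mathbb C^*$. So $b_2$ is one less than the number of distinct nonzero parts.

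In types B, C and D we use two results of Namikawa [N]; see also [LMM, §7].

* If $\lambda_k\ge\lambda_{k+1}+2$, subtract $2$ from the first $k$ parts to get $\lambda'$. Then $\mathcal O_\lambda$ is birationally induced from $0\times\mathcal O_{\lambda'}$ in $\mathfrak{gl}_k\oplus\mathfrak g'$, where $\mathfrak g'$ is a smaller algebra of the same type.
* If all gaps are at most $1$, the orbit is birationally rigid, except for $(2^{2l},1^2)$ in $\mathfrak{so}_{4l+2}$ with $l\ge1$. That orbit is birationally induced from the zero orbit in $\mathfrak{gl}_{2l+1}$.

After $s$ steps of the first kind all gaps are at most $1$, and we have split off $s$ general linear factors. The centre gains one more dimension exactly when the algebra is orthogonal and the final partition is $(2^{2l},1^2)$ with $l\ge0$. The case $l=0$ is $\mathfrak{so}_2=\mathfrak{gl}_1$. Each step preserves the parity of every part. So this happens exactly when the odd parts of $\lambda$ are two consecutive terms. This gives $d$.

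In the symplectic case, the reductive stabiliser is a product of full orthogonal and symplectic groups, so $b_2=0$. In the orthogonal case it is
$$S\Big(\prod_{i\text{ odd}}O_{m_i}\Big)\times\prod_{i\text{ even}}Sp_{m_i}.$$
Its character group has rank one if the first factor is $SO_2$, that is, if there are exactly two odd parts and they are equal. Otherwise it has rank zero. This gives $d_0$.

Finally, the orbit $(3A_1)''$ in $E_7$ is even, with a single node labelled $2$. Its Jacobson–Morozov resolution shows that it is birationally induced from the zero orbit in $\mathfrak e_6\oplus\mathbb C$. Its reductive stabiliser has Lie algebra $\mathfrak f_4$. So $d=d_0=1$. ∎

## 8. Proof of Corollary D

**1.** Choose $X$ with $[X,\bar X]=0$, so that $\mathfrak h=\bar{\mathfrak h}$. If $\tau\in\mathcal T$, then $\mathfrak h\subset\mathfrak p_\tau\cap\bar{\mathfrak p}_\tau=\mathfrak l_\tau$. So $\tau$ is central in $\mathfrak h$. By Lemma 7 and Proposition 5, $g_\tau$ is the metric of (KBK) with $\tau_1=\tau$.

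**2.** After rotating $J$ and $K$, the metric $|c|^{-1}D_c^*g_\tau$ lies in $\mathcal H(\mathcal O)$. Its moment map is $|c|^{-1}\mu_1\circ D_c$. The set $P_\tau\cdot X$ is the unique open orbit in the cone $\mathcal O'+\mathfrak n_\tau$, so $D_c$ preserves it. By (1) and Proposition 5,
$$|c|^{-1}D_c^*g_\tau=g_{\tau/|c|}.$$
This proves invariance for $|c|=1$.

For $|c|\ge1$ these metrics form a precompact family in $C^\infty_{\rm loc}$. This follows from (3), Lemma 3 and (R), as in Proposition 8. Every limit as $c\to\infty$ satisfies $|\mu_1|^2=\frac12|\nu|^2$. It therefore has weight $0$ and equals $g_0$.

**3.** Write $P=LN$ with $\mathfrak l=\bar{\mathfrak l}$, and identify $T^*(G_c/P)$ with $G_c\times_P\mathfrak n$. By (I1), this space has a dense orbit $M=G_cx$, with $x=[1,X]$, which covers a nilpotent orbit.

Let $x_0=[1,0]$ and $\sigma=\mu_1(x_0)$. By (2), $\sigma$ is determined by the restriction of the metric to the zero section. It is fixed by $G\cap P$, so it is central in $\mathfrak l$.

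For $0\ne A\in\bar{\mathfrak n}$ we have $\xi_{\bar A}(x_0)=0\ne\xi_A(x_0)$. By (7), $\mathrm{ad}(i\sigma)$ is negative definite on $\bar{\mathfrak n}$. So $P_\sigma=P$. Identity (3) extends to $x_0$ by continuity and gives $\inf_M|\mu_1|=|\sigma|$.

For $p\in P$, the function $t\mapsto\langle\mu_1(e^{-it\sigma}px),\sigma\rangle$ has derivative $-|\xi_\sigma|_g^2\le0$. It tends to $|\sigma|^2$, because $e^{-it\sigma}px\to x_0$. Thus $\sigma$ satisfies (1). By Proposition 5 it determines the metric on $M$, and hence everywhere by continuity. ∎
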